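# Zero-cycles on rationally connected varieties over function fields and Laurent fields

Claude

*Autonomous unpublished manuscript*

## 1. Results

Throughout, $k$ is algebraically closed. An *SRC variety* is a smooth, projective, geometrically connected, separably rationally connected variety. In characteristic zero the last condition is rational connectedness. Write $A_0(X)=\ker(\deg:CH_0(X)\to\mathbb Z)$.

### Previous results

SRC varieties over function fields of $k$-curves have rational points, by Graber–Harris–Starr and de Jong–Starr [GHS, dJS]. Over such fields and over $k((t))$, in characteristic zero, $A_0(X)=0$ was known for surfaces (Colliot-Thélène [CT1]) and for complete intersections of low degree (Pirutka [P]). Over $k((t))$ it was also known in the case of good reduction (Kollár [K3]).

The strongest general result I know is Tian's theorem [T]. For $X$ rationally connected over $k((t))$, with $\operatorname{char}k=0$, it gives $CH_0(X)\cong\mathbb Z$ under any one of these hypotheses:

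1. $\dim X\le3$.
2. The integral Hodge/Tate conjecture holds for one-cycles on rationally connected varieties of dimension at most $\dim X$.
3. The Tate conjecture holds for surfaces over finite fields.

The conjecture in (2) was known for threefolds (Voisin [V1]), for certain classes such as Fano fourfolds (Höring–Voisin [HV]), and in general assuming (3) (Voisin [V2]). The later work I recall, notably Kollár–Tian [KT], does not remove these hypotheses. This account of the literature is from memory.

### New results

Let $X$ be a variety over a field $F\supset k$. Define *constant equivalence* $\sim$ on $X(F)$ as the equivalence relation generated by $\varphi(\tau)\sim\varphi(\tau')$. Here $T$ is a smooth projective connected curve over $k$, $\varphi:T_F\to X$ is an $F$-morphism, and $\tau,\tau'\in T(k)$.

**Theorem A.** *Let $F$ have transcendence degree one over $k$, in any characteristic, and let $X$ be an SRC variety over $F$. Any two points of $X(F)$ are constant equivalent, and $\deg:CH_0(X)\to\mathbb Z$ is an isomorphism.*

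**Theorem B.** *Let $X$ be an SRC variety of any dimension over $k((t))$.*

1. *If $\operatorname{char}k=0$, then $\deg:CH_0(X)\to\mathbb Z$ is an isomorphism.*
2. *Suppose $\operatorname{char}k=p>0$ and $X$ has a regular projective model whose reduced special fibre has simple normal crossings. Then the degree is surjective and $A_0(X)$ is killed by a power of $p$.*

**Theorem C.** *For every smooth projective rationally connected complex variety $X$, the group $H_2(X,\mathbb Z)$ is generated by classes of rational curves. In particular, the integral Hodge conjecture holds for one-cycles on $X$.*

Theorem B(1) removes all three alternative hypotheses from Tian's theorem. We deduce it from the global Theorem A. Theorem C, proved independently, establishes the conjecture behind Tian's hypothesis (2). No proof uses [T] or the minimal model program.

The strategy of smoothing a curve and then degenerating it differently comes from [GHS, dJS]. Lemma 3 is the comb method of Kollár–Miyaoka–Mori. The passage to the special fibre in §4 follows [SS, EW, T]. The elliptic degenerations in §5 are related to an argument of Gabber and to Benoist–Ottem [BO].

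## 2. Tools

A map $f:\mathbb P^1\to X$ is *very free* if $f^*T_X$ is ample, or equivalently if $H^1(f^*T_X(-2))=0$. We assume $\dim X>0$ throughout, as the theorems are trivial otherwise.

**(T1)** [K1, IV.3.9, IV.3.11] For any points $x,y$ of an SRC variety over $k$, there is a very free $f$ with $f(0)=x$ and $f(\infty)=y$. Being SRC is open in smooth projective families.

**(T2)** (Bloch–Srinivas; see [CT2, Prop. 11].) For an SRC variety over any field, $A_0(X)$ is killed by a positive integer.

**(T3)** [K1, I.2, II.1] Let $\mathcal D\to S$ be a flat projective family of nodal curves over a smooth quasi-projective variety. Let $\mathcal D\to B$ be a morphism to a quasi-projective variety, and let $\mathcal Y\to B$ be smooth and quasi-projective. The $B$-morphisms $f:D_s\to\mathcal Y$ form an $S$-scheme $H$ with quasi-projective connected components. Put $h^i=h^i(D_s,f^*T_{\mathcal Y/B})$. Then
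$$\dim_f H_s\le h^0,\qquad \dim_fH\ge\dim S+h^0-h^1,$$
and $H\to S$ is smooth at $f$ if $h^1=0$.

Suppose also that $B$ is a point and $p,p'$ are disjoint sections through smooth points of the fibres. Then evaluation $H\to S\times\mathcal Y^2$ is smooth at $f$ if $H^1(f^*T_{\mathcal Y}(-p-p'))=0$.

**(T4)** (Grothendieck's connectedness theorem [SGA2, XIII.2.1].) Let $A$ be a complete noetherian local domain of dimension $n$, and let $f_1,\dots,f_r$ lie in its maximal ideal. Then $\operatorname{Spec}A/(f_1,\dots,f_r)$ remains connected after removing any closed subset of dimension less than $n-r-1$.

We also use the following standard form of flattening.

**Lemma 1.** *Let $\mathcal C\to V$ be a flat projective family of curves over a quasi-projective variety, with geometrically integral generic fibre. Let $M^\circ$ be a smooth quasi-projective variety dominating $V$, and let $\Phi:\mathcal C_{M^\circ}\dashrightarrow Z$ be a rational map to a projective variety. Choose a compactification $M_1\supset M^\circ$ projective over $V$.*

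*There is a projective birational morphism $M\to M_1$, with $M$ normal, such that the closure $\Gamma\subset\mathcal C_M\times Z$ of the graph of $\Phi$ has fibres of dimension at most one over $M$. This persists under further projective birational modifications. If $\Phi$ is a morphism, we may take $M\to M_1$ to be an isomorphism over $M^\circ$.*

*Proof.* The graph over the generic point defines a rational map $M_1\dashrightarrow\operatorname{Hilb}(\mathcal C\times Z/V)$. It is defined on $M^\circ$ if $\Phi$ is a morphism. Let $M$ be the normalization of the closure of its graph. The pullback of the universal subscheme, to $M$ or to any further modification, has one-dimensional fibres and contains $\Gamma$. ∎

## 3. Proof of Theorem A

We place two given sections on the two lines of a singular conic and deform to a general conic. We then show that the two lines can be exchanged within a connected family of pairs of distinct lines.

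### 3.1. Reductions

Let $x_1,x_2\in X(F)$. To prove $x_1\sim x_2$, we may descend the data and assume that $F$ is finitely generated. Choose $t$ with $F/k(t)$ finite separable.

The Weil restriction $X'=\operatorname{Res}_{F/k(t)}X$ is geometrically a product of conjugates of $X$, so it is SRC. Moreover,
$$\operatorname{Mor}_{k(t)}(T_{k(t)},X')=\operatorname{Mor}_F(T_F,X)$$
functorially in the $k$-scheme $T$. We may therefore assume $F=k(B)$ with $B=\mathbb P^1$.

Choose a flat projective model $\mathcal X\to B$. By Néron smoothening [BLR, §3.1, Thm. 3], after finitely many blow-ups centred in closed fibres, every section lies in the smooth locus $\mathcal X^{\rm sm}$ of $\mathcal X\to B$. We identify $F$-points with sections and put $\mathcal T=T_{\mathcal X^{\rm sm}/B}$. Let $B^\circ\subset B$ be a dense open set over which the fibres are SRC.

**Lemma 2.** *Let $P$ be a connected $k$-scheme of finite type. Let $U\subset P\times B$ be an open set meeting $\{p\}\times B$ for every $p\in P(k)$, and let $\varphi:U\to\mathcal X$ be a $B$-morphism. Then the induced points $\varphi_p\in X(F)$ are all constant equivalent.*

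*Proof.* Any two closed points of $P$ are joined by a chain of images of smooth connected curves. So we may assume that $P$ is such a curve, with smooth compactification $T$. Then $\varphi$ induces a rational map $T_F\dashrightarrow X$, defined at each $p\in P(k)$ with value $\varphi_p$. It extends to $T_F$ because $X$ is projective. ∎

**Lemma 3.** *Every section $s$ is constant equivalent to a section $s'$ with $H^1(B,s'^*\mathcal T)=0$.*

*Proof.* Put $h=h^1(B,s^*\mathcal T)$. Choose $c>0$ with
$$H^0(B,s^*\mathcal T^\vee\otimes\omega_B(-c))=0.$$
Let $m=h+c$, and choose distinct points $b_1,\dots,b_m\in B^\circ$.

For $J\subset\{1,\dots,m\}$, let $\mathcal D^J$ be the blow-up of $B\times\mathbb A^J$ along the disjoint subvarieties $\{b_j\}\times\{z_j=0\}$, $j\in J$. It is flat over $\mathbb A^J$. Its fibre over $z$ is $B$ with a rational tooth attached at each $b_j$ for which $z_j=0$. Write $\mathcal D$ for the family with $J=\{1,\dots,m\}$.

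Define a $B$-morphism $f:D_0\to\mathcal X^{\rm sm}$ using $s$ on $B$ and a very free curve in $\mathcal X_{b_j}$ through $s(b_j)$ on the $j$-th tooth. On each tooth $H^1(f^*\mathcal T(-1))=0$, so $h^1(D_0,f^*\mathcal T)=h$.

By (T3), some irreducible component $P\ni f$ of the scheme of maps has image of dimension at least $m-h=c$ in $\mathbb A^m$. Give $P$ its reduced structure. Let $J$ be the set of $j$ for which $z_j$ is not identically zero on $P$. Then $|J|\ge c$. Discarding the other teeth gives a $B$-morphism
$$g:\mathcal D^J\times_{\mathbb A^J}P\to\mathcal X^{\rm sm}.$$

Consider $g^*\mathcal T^\vee\otimes\omega_B$ on the fibre over $f$. Any section vanishes on the teeth, where the bundle is a sum of negative line bundles. It therefore vanishes at $c$ or more points of $B$, and so is zero.

A general point of $P$ has fibre $B$ and gives a section $s'$. By semicontinuity and Serre duality, $H^1(B,s'^*\mathcal T)=0$. Lemma 2 gives $s\sim s'$. ∎

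From now on we assume $H^1(B,x_i^*\mathcal T)=0$ for $i=1,2$.

### 3.2. Exchanging the lines of a conic

Choose coordinates $[t_0:t_1]$ on $B$ with $o=[1:0]\in B^\circ$. Let $L_i$ be the affine space of forms of degree $i$ in $t_0,t_1$. Over $V=L_1\times L_2\cong\mathbb A^5$, consider the family of plane conics
$$\mathcal C:\quad y^2-a_1y+a_2=0.$$
Projection to $[t_0:t_1]$ defines a morphism $\mathcal C\to B$.

Put $W=L_1\times L_1\cong\mathbb A^4$ and define
$$q:W\to V,\qquad q(\ell_1,\ell_2)=(\ell_1+\ell_2,\ell_1\ell_2).$$
The conic over $q(\ell_1,\ell_2)$ is the union of the lines $y=\ell_1$ and $y=\ell_2$. Each maps isomorphically to $B$.

Let $\iota$ exchange $\ell_1$ and $\ell_2$. Let $\Delta\subset W$ be the diagonal, which has dimension two, and put $W^\circ=W\setminus\Delta$.

**Lemma 4.** *Let $M$ be a normal integral variety, proper and surjective over $V$. For every closed point $(m,w)$ of $M\times_VW^\circ$, the points $(m,w)$ and $(m,\iota w)$ lie in the same connected component.*

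*Proof.* Take the Stein factorization $M\to M'\to V$. The variety $M'$ is normal of dimension five and finite over $V$. The map
$$M\times_VW^\circ\to M'\times_VW^\circ$$
is proper and surjective with connected fibres, so it induces a bijection on connected components. We may thus assume $M=M'$.

The scheme $Q=M\times_VW$ is finite over $W$. It is cut out by five equations in the normal nine-dimensional variety $M\times W$.

Let $Z$ be an irreducible component of $Q$ containing $(m,w)$. Then $\dim Z\ge4$, so the finite map $Z\to W$ is surjective. Choose $z\in Z$ over $0\in W$. This point is fixed by $\iota$, so it also lies on $\iota Z$.

The completed local ring of $M\times W$ at $z$ is a domain of dimension nine, since normal varieties are analytically normal. The inverse image of $\Delta$ in $Q$ has dimension at most
$$2<9-5-1.$$
By (T4), the complement of this inverse image in $\operatorname{Spec}\widehat{\mathcal O}_{Q,z}$ is connected. Its image in $Q^\circ=M\times_VW^\circ$ contains the generic points of $Z$ and $\iota Z$, by faithful flatness of completion.

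Hence the irreducible sets $Z\cap Q^\circ$ and $\iota Z\cap Q^\circ$ lie in one connected component of $Q^\circ$. They contain $(m,w)$ and $(m,\iota w)$ respectively. ∎

### 3.3. Lifting the general conic

Let
$$S=\{(\ell_1,\ell_2,\epsilon)\in W\times\mathbb A^1:\ \ell_1-\ell_2\notin kt_0\}.$$
Map $S$ to $V$ by taking the conic
$$(y-\ell_1)(y-\ell_2)=\epsilon^2t_0^2.$$
The forms $u=y-\ell_1$, $v=y-\ell_2$ and $t_0$ are coordinates on $\mathbb P^2$. So this conic is smooth when $\epsilon\ne0$, in every characteristic.

Put $w_0=(t_1,0)$. The fibre of $S\to V$ over $q(w_0)$ has exactly two points, $(w_0,0)$ and $(\iota w_0,0)$. Since $\dim S=\dim V$, the map $S\to V$ is dominant.

Blow up $\mathcal C_S$ along $u=v=\epsilon=0$. This is the usual resolution of $uv=\epsilon^2$, and it gives a flat family of nodal curves $\mathcal D\to S$. The fibre over $(w_0,0)$ is a reduced chain
$$D=B_1\cup E\cup B_2.$$
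Here $B_1$ and $B_2$ are the lines $y=t_1$ and $y=0$, and $E\cong\mathbb P^1$ maps to $o\in B$.

Define $f:D\to\mathcal X^{\rm sm}$ by $x_i$ on $B_i$, and on $E$ by a very free curve in $\mathcal X_o$ joining $x_1(o)$ to $x_2(o)$. The sequence
$$0\to(f^*\mathcal T|_E)(-2)\to f^*\mathcal T\to x_1^*\mathcal T\oplus x_2^*\mathcal T\to0$$
shows that $H^1(D,f^*\mathcal T)=0$.

By (T3), $f$ has an irreducible neighbourhood $M^\circ$ in the scheme of maps that is smooth over $S$. In particular, $M^\circ$ dominates $V$. The universal map gives a rational map over $B$,
$$\Phi:\mathcal C_{M^\circ}\dashrightarrow\mathcal X,$$
defined away from the nodes of the conics.

Apply Lemma 1 to obtain a normal variety $M$, projective and surjective over $V$. Choose $m_0\in M(k)$ above $f\in M^\circ$. On the two lines of $C_{m_0}$, the map $\Phi$ induces $x_1$ and $x_2$.

### 3.4. Conclusion

Suppose $m\in M(k)$ and $C_m$ is a pair of distinct lines. We claim that $\Phi$ is defined at all but finitely many points of $C_m$.

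The projection $\Gamma\to\mathcal C_M$ from the graph closure is proper and birational. Since $\dim\Gamma_m\le1$, it has finite fibres over all but finitely many points of $C_m$. Away from the node of $C_m$, the variety $\mathcal C_M$ is smooth over $M$ along $C_m$, and hence normal there. The claim follows from Zariski's main theorem.

Now put $P=M\times_VW^\circ$. Parametrizing the *first* line, $y=\ell_1$, gives a $B$-morphism $j:P\times B\to\mathcal C_M$. By the claim, $\Phi\circ j$ satisfies the hypothesis of Lemma 2 on every connected component of $P$. It induces $x_1$ at $(m_0,w_0)$ and $x_2$ at $(m_0,\iota w_0)$. Lemma 4 therefore gives $x_1\sim x_2$.

It remains to compute $CH_0(X)$, for arbitrary $F$ as in the theorem. For $\varphi:T_F\to X$ with $T$ defined over $k$, consider
$$\operatorname{Pic}^0(T)\to A_0(T_F)\xrightarrow{\varphi_*}A_0(X).$$
The source is divisible because $k$ is algebraically closed. The target has finite exponent by (T2). So the map is zero, and constant equivalent points are rationally equivalent.

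By [GHS, dJS] there is a point $x_0\in X(F)$. Let $z$ be any closed point of $X$, with residue field $F'$. This field also has transcendence degree one over $k$. Hence the tautological $F'$-point above $z$ is rationally equivalent to $x_0$ on $X_{F'}$. Pushing forward gives $[z]=[F':F]\,[x_0]$. Thus $[x_0]$ generates $CH_0(X)$, and the degree is an isomorphism. ∎

## 4. Proof of Theorem B

### 4.1. A group attached to the special fibre

Let $R$ be an excellent henselian discrete valuation ring with residue field $k$. Let $\mathcal X$ be a regular flat projective $R$-model of an SRC variety $X$, with special fibre $Y=\sum_{i\in I}m_iD_i$. Intersection numbers define
$$\rho:CH_1(\mathcal X)\to\mathbb Z^I,\qquad Z\mapsto(Z\cdot D_i)_i.$$

This map is surjective. Indeed, at a general closed point of $D_i$, take a regular one-dimensional germ transverse to $D_i$. Its closure is integral and finite over $R$, hence local because $R$ is henselian. Its image under $\rho$ is the $i$-th basis vector.

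Let $\Lambda(Y)$ be the quotient of $\mathbb Z^I$ by the images of curves contained in $Y$. The localization sequence for Chow groups factors the degree as
$$CH_0(X)\twoheadrightarrow\Lambda(Y)\xrightarrow{\ \delta\ }\mathbb Z,\qquad\delta((n_i))=\sum m_in_i.\tag{1}$$

The pair $(\Lambda(Y),\delta)$ depends only on the scheme $Y$. For a curve $Z\subset D_j$ and $i\ne j$, the number $Z\cdot D_i$ is computed from the Cartier divisor $D_i\cap D_j$ on $D_j$. The remaining number $Z\cdot D_j$ is determined by $\sum_i m_i(Z\cdot D_i)=0$.

### 4.2. Approximation

Now take $R=k[[t]]$, and let $\mathcal X$ be a regular projective model of the given $X$ with $Y_{\rm red}$ a simple normal crossing divisor. In characteristic zero such a model exists by Hironaka's theorem. Let $R^h$ be the henselization of $k[t]_{(t)}$.

Descend $\mathcal X$ to a flat projective scheme over a finitely generated $R^h$-subalgebra $A\subset R$. By (T1), there is $0\ne a\in A$ such that the fibres over $\operatorname{Spec}A[1/a]$ are SRC.

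Greenberg's approximation theorem [G] gives, for every $N$, an $R^h$-homomorphism $\psi:A\to R^h$ congruent to the inclusion modulo $t^N$. Take $N>\max(1,\operatorname{ord}_t a)$, and let $\mathcal X'$ be the resulting flat projective $R^h$-scheme.

Since $\psi(a)\ne0$, its generic fibre $X'$ is SRC. The models $\mathcal X$ and $\mathcal X'$ agree modulo $t^2$. They therefore have the same special fibre, and their local rings at closed points have the same dimensions and embedding dimensions. Thus $\mathcal X'$ is regular.

The fraction field of $R^h$ is algebraic over $k(t)$, so Theorem A applies to $X'$. Applying (1) to $X'$ shows that $\delta$ is an isomorphism. Applying (1) to $X$ then shows that its degree map is surjective. Hence
$$CH_0(X)\cong\mathbb Z\oplus A_0(X).$$

Put $d=\dim X$, and let $n>0$ be invertible in $k$. For a model such as $\mathcal X$, the theorem of Saito–Sato [SS] states that
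$$CH_1(\mathcal X)/n\cong H^{2d}_{\text{ét}}(\mathcal X,\mu_n^{\otimes d}).$$
By proper base change, the right side is isomorphic to $(\mathbb Z/n)^I$. The surjection $\rho\bmod n$ is therefore bijective. Consequently
$$CH_0(X)/n\cong\Lambda(Y)/n\cong\mathbb Z/n.$$
So $A_0(X)/n=0$ for every $n$ invertible in $k$. Both assertions now follow from (T2). ∎

## 5. Proof of Theorem C

We work over $\mathbb C$ with integral singular homology. Let $N\subset H_2(X)$ be the subgroup generated by rational curves. We show that certain tori have classes in $N$, and then that these tori generate $H_2(X)$.

### 5.1. Tori swept out by nodal curves

Let $E_0$ be two copies of $\mathbb P^1$ glued at $0$ and at $\infty$.

**Lemma 5.** *Let $\alpha$ be a loop in the space of maps $f:E_0\to X$ with $H^1(f^*T_X)=0$, and let $\gamma$ be a loop in $E_0$. Then the class $\operatorname{ev}_*(\alpha\times\gamma)$ lies in $N$.*

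*Proof.* Put $A=H_2(X)/N$. By universal coefficients, choose $\xi\in H^2(X,A)$ inducing the quotient map. It pulls back to zero on every rational curve.

*Step 1: a compactified family.* Let $\mathcal E\to\mathbb A^1$ be the minimal resolution of the Legendre family of plane cubics
$$y^2=x(x-1)(x-\lambda).$$
Its singular fibres lie over $0$ and $1$, and both are isomorphic to $E_0$. For $0<\lambda<1$, the cycles over the intervals $[0,\lambda]$ and $[\lambda,1]$ form a basis of $H_1(E_\lambda)$. They are vanishing cycles at $0$ and $1$ respectively.

Consider the scheme of pairs $(\lambda,f:E_\lambda\to X)$ with $H^1(f^*T_X)=0$. Let $M^\circ$ be its connected component containing $\alpha$. It is smooth over $\mathbb A^1$ by (T3).

Apply Lemma 1 to the evaluation map, and then resolve singularities. We obtain a smooth variety $M\supset M^\circ$, projective over $\mathbb A^1$, whose fibres over $0$ and $1$ have normal crossing support.

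Put $Y=M\times_{\mathbb A^1}\mathcal E$. Its singularities are locally of the form $uv=z_1^{a_1}\cdots z_r^{a_r}$. These are normal toric singularities, and hence rational.

Let $\Gamma$ be the normalized graph closure, with projections $c:\Gamma\to Y$ and $g:\Gamma\to X$. The map $c$ is projective and birational, with connected fibres of dimension at most one. It is an isomorphism over $M^\circ\times_{\mathbb A^1}\mathcal E$.

*Step 2: the class $g^*\xi$ descends to $Y$.* Since $Y$ has rational singularities and $\Gamma$ is normal, the Leray sequence for a resolution of $\Gamma$ gives $R^1c_*\mathcal O_\Gamma=0$. Also, $R^2c_*$ vanishes on coherent sheaves. Hence every reduced fibre $G$ of $c$ satisfies $H^1(G,\mathcal O_G)=0$.

It follows that $G$ is a point or a union of smooth rational curves, and that $H^1(G,A)=0$. Moreover $g^*\xi|_G=0$, since $H^2(G,A)$ is the direct sum of the corresponding groups for the components.

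By proper base change, $c_*A=A$, $R^1c_*A=0$, and $g^*\xi$ has zero image in $H^0(Y,R^2c_*A)$. The Leray sequence now gives
$$g^*\xi=c^*\eta\qquad\text{for some }\eta\in H^2(Y,A).$$

*Step 3: two degenerations.* For every $\lambda$, define
$$\beta_\lambda:H_1(M_\lambda)\times H_1(E_\lambda)\to A,\qquad(a,b)\mapsto\langle\eta,a\times b\rangle.$$
Outside a finite set $\Sigma\supset\{0,1\}$, both families are smooth and proper. There $\beta_\lambda$ is invariant under parallel transport.

Let $\mathbb D$ be a sufficiently small disc about $\lambda_0\in\{0,1\}$. Each of $M_{\mathbb D}$, $\mathcal E_{\mathbb D}$ and $Y_{\mathbb D}$ deformation retracts onto its central fibre. Therefore the inclusion
$$Y_{\mathbb D}\subset M_{\mathbb D}\times\mathcal E_{\mathbb D}$$
induces an isomorphism on homology. This gives the following property.

$(*)$ *For $\lambda\in\mathbb D$, including $\lambda_0$, the pairings $\beta_\lambda$ are all induced by one bilinear pairing $H_1(M_{\mathbb D})\times H_1(\mathcal E_{\mathbb D})\to A$.*

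In particular, for $\lambda$ near $\lambda_0$, the vanishing cycle pairs to zero with all of $H_1(M_\lambda)$. Transport these statements from $0$ and from $1$ along a path that follows the real interval, with small detours around $\Sigma$. The two vanishing cycles form a basis, so $\beta_\lambda=0$ along this path. Hence $\beta_\lambda=0$ for all $\lambda\notin\Sigma$.

Finally, take $\lambda_0=0$. The compact loop $\alpha$ lies where $M\to\mathbb A^1$ is a submersion, so it can be moved into a nearby fibre $M_\lambda$. The map $H_1(E_\lambda)\to H_1(\mathcal E_{\mathbb D})=H_1(E_0)$ is surjective, so the class of $\gamma$ also comes from that fibre. By $(*)$,
$$\langle\xi,\operatorname{ev}_*(\alpha\times\gamma)\rangle=\beta_0(\alpha,\gamma)=0.\qquad∎$$

### 5.2. A family of curves with connected general fibre

Fix $x_0\in X$. Let $\mathcal H$ be the scheme of very free maps $f$ with $f(0)=x_0$, and put $e(f)=f(\infty)$. The map $e:\mathcal H\to X$ is smooth and surjective by (T1) and (T3).

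Call a morphism to $X$ *good* if its generic fibre is nonempty and geometrically irreducible. We use the following observation.

$(**)$ *An irreducible smooth $X$-scheme that receives an $X$-morphism from a good one is good.*

Indeed, the Galois group permutes the disjoint components of its geometric generic fibre transitively, and it fixes the component receiving that morphism.

We also use a theorem of Kollár [K2] (see also [KS]): *there is an irreducible family $W$ of very free maps sending $0$ to $x_0$ such that the evaluation map $W\times(\mathbb P^1\setminus\{0\})\to X$ is good.* Reparametrize by translations of $\mathbb P^1\setminus\{0\}\cong\mathbb A^1$ so that the evaluation point becomes $\infty$. By $(**)$, some connected component of $\mathcal H$ is good.

**Lemma 6.** *Some good component $H$ of $\mathcal H$ satisfies $e(H)=X$.*

*Proof.* Choose a good component $H$ whose open image $e(H)$ is maximal. Suppose $x\notin e(H)$, and choose $g\in\mathcal H$ with $e(g)=x$.

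Let $\mathcal D\to\mathbb A^1$ be the blow-up of $\mathbb P^1\times\mathbb A^1$ at $(1,0)$ and $(\infty,0)$. Let $p_0,p_1,p_\infty$ be the strict transforms of the three corresponding constant sections. Let $\mathcal G$ parametrize maps $h:D_z\to X$ satisfying
$$h(p_0)=x_0,\qquad H^1(h^*T_X(-p_0-p_i))=0\quad(i=1,\infty).$$
By (T3), both maps $(z,h(p_i)):\mathcal G\to\mathbb A^1\times X$ are smooth. Over $z\ne0$, the scheme $\mathcal G$ is $\mathbb G_m\times\mathcal H$.

For $f\in H$, define a map on $D_0$ as follows. Contract the main component to $x_0$, use $f$ on the tooth containing $p_\infty$, and use $g$ on the other tooth. On each tooth, the node has coordinate $0$ and the marked point has coordinate $\infty$. The required vanishings hold because $f$ and $g$ are very free and $H^1(\mathbb P^1,\mathcal O(-1))=0$.

This maps $H$ into one connected component $G$ of $\mathcal G$. By $(**)$, $G$ is good for evaluation at $p_\infty$. Its dense open part over $z\ne0$ is $\mathbb G_m\times H'$ for a component $H'$ of $\mathcal H$, which is therefore good.

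The two smooth maps $G\to\mathbb A^1\times X$ have open images. Hence $e(H')\supset e(H)$, and some $f'\in H'$ has $f'(1)=x$. Since $H'$ is stable under the connected group $\operatorname{Aut}(\mathbb P^1,0)$, we get $x\in e(H')$. This contradicts maximality. ∎

### 5.3. Generating $H_2(X)$

Take $H$ as in Lemma 6. By generic topological triviality [Ve], $e:H\to X$ is a fibre bundle with connected fibres over a dense Zariski open set $X^\circ$.

Fix a path from $0$ to $\infty$ in $\mathbb P^1$. Evaluation along it is a homotopy from the constant map $H\to\{x_0\}$ to $e$. For a singular one-chain $a$ in $H$, let $C(a)$ be the cone swept out in $X$. This is linear in $a$, and $\partial C(a)=e_*a$ when $a$ is a cycle.

Let $U\subset X$ be a ball over which the submersion $e$ has a section $\sigma$. Such balls cover $X$. Define
$$s_U:H_1(e^{-1}U)\to H_2(X,U)=H_2(X),\qquad a\mapsto[C(a)].$$

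**Claim.** *The image of $s_U$ lies in $N$.*

Put $U^\circ=U\cap X^\circ$. The connected manifold $e^{-1}U^\circ$ is the complement of a nowhere dense analytic subset of $e^{-1}U$. Its fundamental group therefore surjects onto that of $e^{-1}U$.

By the fibre bundle sequence, $\pi_1(e^{-1}U^\circ)$ is generated by loops in one fibre $H_x$ and loops in $\sigma(U^\circ)$. The latter contract in $\sigma(U)$. It suffices to treat a loop $a$ in $H_x$.

Fix $f_0\in H_x$. Glue each member of $a$ to $f_0$ at $0$ and $\infty$. This gives a loop $\alpha$ of maps $f:E_0\to X$. They satisfy $H^1(f^*T_X)=0$ because both components are very free.

Let $\gamma$ follow our fixed path on the first component and return along the second. On the second half of $\gamma$, evaluation is independent of the parameter of $\alpha$. Hence
$$\operatorname{ev}_*(\alpha\times\gamma)=\pm s_U(a),$$
and Lemma 5 proves the claim.

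Now represent any class of $H_2(X)$ by a map $\varphi:S\to X$ from a closed oriented surface. Triangulate $S$ so that each triangle $\tau$ maps into a ball $U_\tau$ as above. Since $X\setminus X^\circ$ has real codimension at least two, a small perturbation moves the one-skeleton into $X^\circ$.

The one-skeleton then lifts to $H$, because $e$ is a bundle with path-connected fibres over $X^\circ$. Let $a_\tau$ be the lifted oriented boundary of $\tau$. The edges cancel in pairs, so $\sum_\tau a_\tau=0$ as a chain. Therefore
$$\varphi_*[S]=\sum_\tau[\varphi_*\tau-C(a_\tau)]=-\sum_\tau s_{U_\tau}(a_\tau)\in N.$$
This proves Theorem C. ∎
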